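# The equation of state of the four-dimensional Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the magnetisation of the nearest-neighbour Ising model on $\mathbb Z^4$ in a full neighbourhood of the critical point, including the ordered phase. It obeys Landau's cubic equation of state, with the logarithmic corrections predicted by the renormalisation group. In particular, the spontaneous magnetisation is asymptotic to a multiple of $(\beta-\beta_c)^{1/2}|\log(\beta-\beta_c)|^{1/3}$, and the critical magnetisation to a multiple of $(h|\log h|)^{1/3}$. The model has no small parameter. The proof rests on a random current estimate which replaces the energy by a product of two distant spins, in general ferromagnetic surroundings. This estimate yields the flow of the coupling constants, and also a convexity property that carries the analysis across the phase transition.

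## 1 Introduction and main results

### 1.1 Background

Four is the upper critical dimension of the Ising model. Renormalisation group calculations [LK, WR, BLZ] predict that Landau theory is correct there, apart from explicit powers of a logarithm. For the order parameter, the prediction is a cubic equation of state whose coefficients vanish logarithmically at the critical point.

Predictions of this kind have been proved for the lattice $\varphi^4$ model at small coupling [GK, HT, BBS], where Lohmann [Loh] also obtained the critical isotherm. The restriction is built into the methods. For example, the renormalisation group step of Brydges and Slade [BS] is contractive when the interaction is already nearly Gaussian. The Ising model is the limit of infinite coupling, and does not lie in the domain of such a step.

For the Ising model itself, the main tools are random currents and reflection positivity. Aizenman and Fernández [AF] proved that the magnetisation has the exponents $1/2$ in $\beta-\beta_c$ and $1/3$ in $h$, with upper and lower bounds that differ by powers of a logarithm. Aizenman and Duminil-Copin [ADC] proved that scaling limits taken from $\beta\le\beta_c$ at zero field are Gaussian. Duminil-Copin and Panis [DCP] found the power laws for the two-point function and the correlation length, and Panis [Pa2] extended these to positive fields for $\beta\le\beta_c$. None of these results identifies the power of a logarithm.

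In this paper we prove the predicted equation of state, on both sides of $\beta_c$ and down to zero field.

### 1.2 The model

For $h>0$, let $\langle\cdot\rangle_{\beta,h}$ be the unique Gibbs state on $\{-1,1\}^{\mathbb Z^4}$ with formal weight
$$\exp\sum_z(\beta\mathcal E_z+h\sigma_z),\qquad \mathcal E_z=\tfrac12\sum_{z'\sim z}\sigma_z\sigma_{z'}.$$
The state at $h=0$ is the limit $h\downarrow0$. The magnetisation is $M(\beta,h)=\langle\sigma_0\rangle_{\beta,h}$, so $M(\beta,0)$ is the spontaneous magnetisation.

For $\beta\le\beta_c$ let $G_\beta(x)=\langle\sigma_0\sigma_x\rangle_{\beta,0}$, and let $G_c=G_{\beta_c}$. For $\beta<\beta_c$ let
$$\chi=\sum_xG_\beta(x),\qquad \xi^2=\frac1{8\chi}\sum_x|x|_2^2\,G_\beta(x).$$
Semicolons denote joint cumulants. At zero field we set $V_{2n}(x_1,\dots,x_{2n})=(-1)^{n-1}\langle\sigma_{x_1};\dots;\sigma_{x_{2n}}\rangle$. For a translation invariant function $F$, the norm $\|F\|$ is the sum of $|F|$ over all arguments but one.

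We write $|x|$ for the sup norm, $\Lambda_n=\{|x|\le n\}$, $\omega(x)=(1+|x|)^{-2}$ and $\sigma_X=\prod_{x\in X}\sigma_x$. Radii are rounded to integers without comment, and $\beta$ is always near $\beta_c$. The constants $c,C>0$ may change from line to line.

### 1.3 Main results

Let $\Theta=-\log\max\{|\beta-\beta_c|^{1/2},h^{1/3}\}$.

**Theorem 1.1.** *There are constants $A,B>0$ with the following property. Let $\bar M(\beta,h)$ be the largest real root of*
$$h=A(\beta_c-\beta)\,\Theta^{-1/3}\bar M+B\,\Theta^{-1}\bar M^3.\tag{1.1}$$
*Then $M(\beta,h)=\bar M(\beta,h)(1+o(1))$ as $(\beta,h)\to(\beta_c,0)$ in any manner with $h\ge0$. In particular,*
$$M(\beta_c+\delta,0)\sim 2^{-1/3}(A/B)^{1/2}\,\delta^{1/2}|\log\delta|^{1/3}\qquad(\delta\downarrow0),\tag{1.2}$$
$$M(\beta_c,h)\sim(3B)^{-1/3}\,h^{1/3}|\log h|^{1/3}\qquad(h\downarrow0).\tag{1.3}$$

The constants are determined by the high-temperature phase, and this leads to a relation with an explicit amplitude. For $\beta>\beta_c$, let the mass $\mathfrak m(\beta)$ be the exponential decay rate of $\langle\sigma_0;\sigma_{ne_1}\rangle_{\beta,0}$.

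**Corollary 1.2.** *As $\delta\downarrow0$,*
$$M(\beta_c+\delta,0)^2\,\frac{\xi(\beta_c-\delta)^4}{\chi(\beta_c-\delta)}\sim\frac9{16\pi^2}|\log\delta|,\qquad \frac{\mathfrak m(\beta_c+\delta)^2}{M(\beta_c+\delta,0)^2}\le\frac C{|\log\delta|}.\tag{1.4}$$

Up to normalisation, the last ratio is the renormalised coupling of the broken phase, whose vanishing underlies the triviality bound on the Higgs mass [LW]. We do not prove a matching lower bound on the mass.

### 1.4 Structure of proof

The proof has three parts.

1. *Localisation of the energy* (Theorem 2.2). Seen from far away, $\mathcal E_0$ is a multiple of an average $Q_0$ of products $\sigma_0\sigma_a$ with $|a|$ large. This plays the role of the operator $\mathrm{Loc}$ in [BS]. We prove it by a mixing estimate for currents. The use of regular scales, and the switching that moves a source, are taken from [ADC]; see also [Pa1], where mixing gives the amplitude of the susceptibility for $d>4$. We need a much faster rate of mixing than those papers provide.

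2. *Flow of coupling constants* (Theorem 2.3). After the replacement, the $\beta$-derivatives of the $V_{2n}$ obey equations of Polchinski's type [Pol]. Shlosman's theorem gives the loop term a sign, so the equations can be truncated, in the spirit of the skeleton inequalities [BFS].

3. *Passage through the transition* (Section 2). The replacement converts a change of $\beta$ into a Kac interaction, as studied in [LP]. Convexity in the Kac coupling bounds the pressure from below by the Landau pressure. An inequality of Simon–Lieb type gives the opposite bound, uniformly as $h\downarrow0$.

### 1.5 Results used in the proof

By a *ferromagnet* we mean a finite zero-field Ising model with pair couplings $J\ge0$. A field is included by means of a ghost vertex $\mathfrak g$. A general reference for (R1)–(R2) is [FFS].

**(R1) Correlation inequalities.** We use the Griffiths, GHS, FKG and Simon–Lieb inequalities. The Gaussian inequality states that, for $|X|$ even,
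$$0\le\langle\sigma_u\sigma_v;\sigma_X\rangle\le\sum_{x\in X}\langle\sigma_u\sigma_x\rangle\langle\sigma_v\sigma_{X\setminus x}\rangle.\tag{1.5}$$
By iteration, every correlation is at most its Wick sum.

In every ferromagnet, $V_{2n}\ge0$ [Shl], $V_4$ is non-decreasing in each coupling [CJN], and $V_4(x_1,\dots,x_4)\le2\langle\sigma_{x_1}\sigma_{x_2}\rangle\langle\sigma_{x_3}\sigma_{x_4}\rangle$ [Aiz]. The product rule for cumulants reads
$$\frac{\partial V_{2n}(X)}{\partial J_{zz'}}=\sum_{Y\subset X,\ |Y|\text{ odd}}V(z,Y)V(z',X\setminus Y)-V_{2n+2}(z,z',X).\tag{1.6}$$
By the Lee–Yang theorem, the moment generating function of the total spin has the form $\prod_i(1+h^2/\alpha_i^2)$. Expansion of its logarithmic derivative gives, for $\beta<\beta_c$,
$$0\le M(\beta,h)-\chi h+\tfrac16\|V_4\|h^3\le\tfrac1{120}\|V_6\|h^5.\tag{1.7}$$

**(R2) Reflection positivity.** For $\beta<\beta_c$, $0\le\hat G_\beta(k)\le C|k|^{-2}$. For all $\beta$ and all $h\ge0$,
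$$\langle\sigma_0;\sigma_x\rangle_{\beta,h}\le C\omega(x).\tag{1.8}$$
This function is non-increasing in each $|x_i|$, and lies between its values at $|x|_1e_1$ and $|x|e_1$ (the MMS inequalities). On an axis it is a positive mixture of decreasing exponentials. The spectral representation and MMS also give $|G_c(x)-G_c(y)|\le C|x|^{-3}$ for $x\sim y$; see [ADC, Section 5].

**(R3) The sharp length** [DCP]. There is a length $L(\beta)$, with $L(\beta_c)=\infty$, such that for $\beta\le\beta_c$,
$$G_\beta(x)\le C\omega(x)e^{-c|x|/L},\qquad G_\beta(x)\ge\frac c{|x|^2\log|x|}\quad(2\le|x|\le L).\tag{1.9}$$
The exponential correlation length is at least $cL/\log L$.

**(R4) Mean-field bounds** [Aiz, AG, AF]. We have $c\chi^2/\log\chi\le d\chi/d\beta\le8\chi^2$ and $M(\beta_c,h)\le Ch^{1/3}|\log h|^C$. By (1.9), $cL^2/\log L\le\chi\le CL^2$. By (1.5) and (1.9), $\partial_\beta G_\beta\le C\log L$. Hence
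$$L(\beta_c-\delta)\le C\delta^{-1/2}|\log\delta|,\qquad0\le G_c-G_{\beta_c-\delta}\le C\delta|\log\delta|.\tag{1.10}$$

**(R5) Improved tree bound** [ADC, Theorems 1.3 and 5.6]. Let $\beta\le\beta_c$, and let $n$ be at most the exponential correlation length. For points at mutual distances exceeding $n$,
$$V_4(x_1,\dots,x_4)\le\gamma\sum_z\prod_{i=1}^4G_\beta(z-x_i),\qquad\gamma=C\Big(\sum_{x\in\Lambda_n}G_\beta(x)^2\Big)^{-c}.\tag{1.11}$$
Also, $\chi_m=\sum_{x\in\Lambda_m}G_\beta(x)$ obeys $\chi_{m'}/m'^2\le C\chi_m/m^2$ for $m\le m'$.

**Lemma 1.3.** *There is $c_0\in(0,\frac14]$ such that, if $n=e^{j/2}$ and $L(\beta)\ge e^{2j/3}$, then $\gamma\le C$ and $\gamma G_\beta(x)\le Cj^{-c_0}\omega(x)$ for $|x|\ge n/2$.*

*Proof.* This is clear if the sum defining $\gamma$ exceeds $\sqrt j$. Otherwise, the Cauchy–Schwarz inequality on dyadic shells gives $\sum_{2^i\le n}(4^{-i}\chi_{2^i})^2\le C\sqrt j$. Thus $\chi_m/m^2\le Cj^{-1/4}$ for some $m\le\sqrt n$, and hence for all larger $m$. By MMS, $G_\beta(x)\le C|x|^{-4}\chi_{|x|/4}$. ∎

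## 2 Reduction to two key theorems

In this section we state Theorems 2.2–2.3 and deduce the main results from them. Their proofs occupy Sections 3–5.

### 2.1 The key theorems

Let $\theta_0=c_0/100$, and fix $\theta\in(0,\theta_0]$. For a large integer $j$, the *scale*, let
$$s=j^\theta,\qquad\ell=e^{j-s/50},\qquad r=\ell e^{-s^7}.\tag{2.1}$$
The length $e^j$ will be comparable to the correlation length. Let $K$ be the law of the difference of two independent uniform points of $\Lambda_{r/2}$. It is supported in $\Lambda_r$, and $K\le Cr^{-4}$, $\hat K\ge0$. Let
$$Q_z=\tfrac12\sum_aK(a)\,\sigma_z\sigma_{z+a}.$$

**Definition 2.1.** Let $|\beta-\beta_c|\le j^2e^{-2j}$, and let $C_0$ be a large fixed constant.

(a) A *local model at $\beta$* is a ferromagnet whose vertex set contains $\Lambda_{\ell+1}$, in which each vertex of $\Lambda_\ell$ interacts only with its lattice neighbours, with coupling $\beta$, and in which
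$$|\langle\sigma_x\sigma_y\rangle-G_c(x-y)|\le\ell^{-2}\qquad(x,y\in\Lambda_\ell).\tag{2.2}$$

(b) An even set $X$ of at most eight vertices outside $\Lambda_\ell$ is *admissible* if $\langle\sigma_x\sigma_y\rangle\le C_0\ell^{-2}$ for $x\in X$ and $y\in\Lambda_{\ell/2}$. When $|X|>2$, we require the same bound for distinct $x,y\in X$.

**Theorem 2.2.** *For large $j$ there are numbers $p_j(\beta)\in[0,j^C]$ such that, for every local model at $\beta$ and every admissible $X$,*
$$|\langle\mathcal E_0-p_j(\beta)Q_0;\sigma_X\rangle|\le e^{-s/3}\ell^{-|X|-2}.\tag{2.3}$$
*With $p_j=p_j(\beta_c)$, they obey $|p_j(\beta)-p_j|\le e^{-s/50}$.*

For $\beta<\beta_c$ let
$$t=\tfrac12\log\chi,\qquad q=\chi^{-2}\frac{d\chi}{d\beta},\qquad w=\chi^{-4}\|V_4\|,\qquad\zeta=\chi/\xi^2.$$

**Theorem 2.3.** *There are $A,\zeta_\infty\in(0,\infty)$ such that, with $B=8\pi^2/(9\zeta_\infty^2)$, as $\beta\uparrow\beta_c$,*
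$$q\sim At^{-1/3},\qquad w\sim6B/t,\qquad\zeta\to\zeta_\infty,\qquad\|V_6\|\le Cw^2\chi^7.$$
*Also, $p_j\sim Aj^{-1/3}$ for each $\theta$.*

Integration of the first statement gives
$$(\beta_c-\beta)\chi\sim A^{-1}t^{1/3}.\tag{2.4}$$

### 2.2 A priori bounds

The next lemma is an inequality of Simon–Lieb type; compare [Gra, DMPS]. It is proved in Section 3.1.

**Lemma 2.4.** *For couplings $J\ge J'\ge0$ and a field $h\ge0$,*
$$\langle\sigma_x;\sigma_y\rangle_{J,h}\le\langle\sigma_x\sigma_y\rangle_{J',0}+\sum_{u,v}\langle\sigma_x\sigma_u\rangle_{J',0}\,(J-J')_{uv}\,\langle\sigma_v;\sigma_y\rangle_{J,h}.$$

We enlarge the model by using the weight $\exp\sum_z(\beta\mathcal E_z+\lambda Q_z+h\sigma_z)$. Its pressure $f(\beta,\lambda,h)$ is convex. For $\lambda\ge0$ and $h>0$ the Gibbs state is unique, and $f$ has gradient $(\langle\mathcal E_0\rangle,\langle Q_0\rangle,M)$. Let $\mathcal R$ be the region
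$$|\beta-\beta_c|\le j^2e^{-2j},\qquad0\le\lambda\le j^2e^{-2j},\qquad0<h\le je^{-3j}.$$
The two lemmas below do not use Theorems 2.2–2.3.

**Lemma 2.5.** *In $\mathcal R$, $M\le j^Ce^{-j}$ and $|\langle\sigma_0\sigma_x\rangle-G_c(x)|\le j^Ce^{-2j}$ for all $x$.*

*Proof.* The lower bound on $\langle\sigma_0\sigma_x\rangle$ follows from (1.10) and Griffiths' inequality. For the upper bounds we may take $\beta-\beta_c=\lambda=\delta=j^2e^{-2j}$ and $h=je^{-3j}$. Let $M_1$ be the magnetisation at this point.

We extrapolate as in [AF]. By GHS, $\partial_\beta M\le8M\partial_hM$ and $\partial_\lambda M\le M\partial_hM$. Along the segment $(\beta_c+u\delta,\,u\delta,\,h+9(1-u)\delta M_1)$, $u\in[0,1]$, this gives $dM/du\le9\delta(M-M_1)\partial_hM$. Since $M=M_1$ at $u=1$, we have $M\ge M_1$ at $u=0$. By (R4), $M_1\le j^C(h+\delta M_1)^{1/3}$, and so $M_1\le j^Ce^{-j}$.

Let $\Gamma(x)=\langle\sigma_0;\sigma_x\rangle$ and $\phi=(\Gamma-G_{\beta_c-\delta})_+$. By GHS, $\|\phi\|_1\le M_1/h\le j^Ce^{2j}$. We apply Lemma 2.4 with $J'$ the nearest-neighbour coupling $\beta_c-\delta$, and obtain
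$$\|\phi\|_\infty\le C\delta\big(\|G_{\beta_c-\delta}\|_2^2+\|\omega*\phi\|_\infty\big)\le C\delta\big(j+\|\phi\|_1^{1/2}\|\phi\|_\infty^{1/2}\big).$$
Therefore $\|\phi\|_\infty\le j^Ce^{-2j}$. ∎

We write $\langle\cdot\rangle_c$ for the critical state.

**Lemma 2.6.** *Let $\lambda=0$, $h\ge0$ and $|\beta-\beta_c|\le\delta$, where $e^{-2j}\le\delta\le j^2e^{-2j}$. Then*
$$\langle Q_0\rangle-\langle Q_0\rangle_c\le\tfrac12M^2+C\delta s^7.\tag{2.5}$$
*If $h=0$ and $\beta\le\beta_c$, then the left-hand side is $O(\delta s^7)$.*

*Proof.* Let $G'=G_{\beta_c-\delta}$. By Lemma 2.4 and (1.8), $\Gamma\le G'+C\delta\,G'*\omega$. By (1.9),
$$(K*G'*\omega)(0)\le C\log\big(L(\beta_c-\delta)/r\big)\le Cs^7.$$
Since $G'\le G_c$, this gives (2.5). For the last statement, we use the same bound with $\Gamma=G_c$, together with $G'\le G_\beta\le G_c$. ∎

### 2.3 Exchange of temperature for a Kac interaction

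For the rest of Section 2 we take $\theta=\theta_0$ and write $p=p_j$.

**Proposition 2.7.** *There is a continuous function $e_j(\beta)$ such that, in $\mathcal R$,*
$$\langle\mathcal E_0\rangle=e_j(\beta)+p\big(\langle Q_0\rangle-\langle Q_0\rangle_c\big)+O(\lambda s^7+e^{-2j}).\tag{2.6}$$

*Proof.* Let $\mathcal O=\mathcal E_0-p_j(\beta)Q_0$. By Theorem 2.3, $p_j(\beta)\le1$. Let $\ell'=\ell j^6$ and $\beta'=\beta_c-(\ell j)^{-2}$.

We work in a large finite box, and decrease couplings continuously in three steps. By Lemma 2.5 and Griffiths' inequality, all the intermediate models obey the upper bounds of that lemma. In particular, $\langle\sigma_x\sigma_y\rangle\le C\omega(x-y)$ on $\Lambda_{2\ell'}$.

*Step 1.* Remove the field in $\Lambda_{\ell'}$, and all $\lambda$-bonds that meet $\Lambda_{\ell'}$. By (1.5) and the bound $K*\omega\le C(r+|\cdot|)^{-2}$, the change in $\langle\mathcal O\rangle$ is at most
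$$ChM\ell'^2+C\lambda\log(\ell'/r)\le e^{-2j}+C\lambda s^7.$$

*Step 2.* Lower the couplings within $\Lambda_{\ell'}\setminus\Lambda_\ell$ to $\beta'$. By (1.10), $G_{\beta'}\ge G_c-C\ell^{-2}/j$. The intermediate models are therefore local models at $\beta$, and each lowered bond is an admissible set. By Theorem 2.2, the change is at most
$$C\ell^{-2}\ell'^4e^{-s/3}\ell^{-4}\le e^{-2j}.$$

*Step 3.* Remove the bonds leaving $\Lambda_{\ell'}$. Let $y$ be an endpoint of such a bond. We apply the Simon–Lieb inequality first with the surface $\{|z|=\ell'/2\}$, and then with the box of radius $\ell'/4$ about $z$. Since $L(\beta')\le C\ell j^2$, this gives $\langle\sigma_0\sigma_y\rangle\le e^{-j^3}$. By (1.5), the change is at most $e^{-j^2}$.

The resulting model on $\Lambda_{\ell'}$ depends only on $\beta$. Thus $\langle\mathcal O\rangle$ is independent of $(\lambda,h)$ up to the stated error. By Lemma 2.5, $(p_j(\beta)-p)(\langle Q_0\rangle-\langle Q_0\rangle_c)=O(e^{-2j})$. We may therefore define $e_j(\beta)$ so that (2.6) is exact at $\lambda=0$, $h=e^{-3j}$. ∎

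### 2.4 Proof of main results

Let $w_j=6B/j$. We introduce scaled variables $\tau\in\mathbb R$ and $y\ge0$ by
$$\beta=\beta_c+\tau e^{-2j}/p,\qquad h=ye^{-3j}w_j^{-1/2},$$
and set
$$F_j(\tau,y)=w_je^{4j}\Big(f(\beta,0,h)-f(\beta_c,0,0)-\int_{\beta_c}^\beta e_j\Big),\qquad m_j=\partial_yF_j=w_j^{1/2}e^jM(\beta,h).$$
The Landau pressure is
$$\Phi(\tau,y)=\max_{m\ge0}U(m),\qquad U(m)=my+\tfrac12\tau m^2-\tfrac1{24}m^4.$$
The maximiser $\bar m(\tau,y)$ is the largest root of $y=-\tau m+m^3/6$.

**Proposition 2.8.** *As $j\to\infty$, $F_j\to\Phi$ and $m_j\to\bar m$, uniformly on bounded subsets of $\mathbb R\times[0,\infty)$.*

*Proof.* All terms $o(1)$ are uniform on bounded sets. By Theorem 2.3, $s^7w_j/p\to0$. We first establish three properties of $F_j$.

(a) By (2.5)–(2.6), for $y>0$,
$$\partial_\tau F_j\le\tfrac12m_j^2+o(1).\tag{2.7}$$

(b) On each bounded rectangle, $F_j$ is within $o(1)$ of a convex function. To see this, let $\beta_0$ correspond to the left side of the rectangle. We integrate (2.6) along the segment $\beta'\mapsto(\beta',p(\beta-\beta'),h)$, $\beta'\in[\beta_0,\beta]$, on which $\lambda=O(e^{-2j})$. The result is
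$$f(\beta,0,h)-\int_{\beta_0}^\beta e_j=f\big(\beta_0,p(\beta-\beta_0),h\big)-p\langle Q_0\rangle_c(\beta-\beta_0)+O(s^7e^{-4j}/p).$$
Apart from the error term, the right-hand side is convex in $(\beta,h)$.

(c) Fix $\tau<0$. By (2.6) with $h\downarrow0$ and the last part of Lemma 2.6, $F_j(\tau,0)=o(1)$. By (2.4), $\chi\sim e^{2j}/|\tau|$. Then (1.7) and Theorem 2.3 give
$$m_j(\tau,y)=\frac y{|\tau|}-\frac{y^3}{6\tau^4}+O\Big(\frac{y^5}{|\tau|^7}\Big)+o(1).\tag{2.8}$$

Now fix $T_0\ge1$. Choose $m_1\ge1$ so that $U(m)<-2$ whenever $m\ge m_1$, $\tau\le T_0$ and $y\le T_0$. Then let $T$ be large. Constants in $O(1/T)$ may depend on $m_1$. For $0\le m\le m_1$ and $-2T\le\tau\le T$, define
$$\Psi_j(\tau,m)=\sup_{y\ge0}\big(my-F_j(\tau,y)\big)+\tfrac12\tau m^2-\tfrac1{24}m^4.$$
By (2.8) and the monotonicity of $m_j$, the supremum is attained in $[0,4Tm_1]$. At $\tau=-T$ and $\tau=-2T$, it is attained at $y=|\tau|(m+O(1/T))+o(1)$, and (c) gives
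$$\Psi_j(\tau,m)=O(1/T)+o(1)\qquad(\tau=-T,\,-2T).\tag{2.9}$$

*Lower bound.* By (b), $\Psi_j(\cdot,m)$ is within $o(1)$ of a concave function. With (2.9), this implies $\Psi_j\le O(1/T)+o(1)$ for $|\tau|\le T$. That is,
$$F_j(\tau,y)\ge U(m)-O(1/T)-o(1)\qquad(|\tau|\le T,\ m\le m_1).\tag{2.10}$$

*Upper bound.* Suppose that $y>0$, $|\tau|\le T$ and $m=m_j(\tau,y)\le m_1$. For $\tau'\in[-T,\tau]$, the supremum in $\Psi_j(\tau',m)$ is attained at the point $y'\ge y$ where $m_j(\tau',y')=m$. Hence, by (2.7),
$$\partial_{\tau}\Psi_j(\tau',m)=\tfrac12m^2-\partial_\tau F_j(\tau',y')\ge-o(1).$$
We integrate from $-T$ and use (2.9), to obtain
$$F_j(\tau,y)\le U(m)+O(1/T)+o(1).\tag{2.11}$$

The assumption $m_j(\tau,y)\le m_1$ holds for large $j$ whenever $|\tau|,y\le T_0$. If not, then since $m_j(-T,y)<m_1$, there is $\tau'\in(-T,\tau)$ with $m_j(\tau',y)=m_1$. Then (2.11) gives $F_j(\tau',y)<-1$, which contradicts (2.10) with $m=0$. We let $j\to\infty$ and then $T\to\infty$, and conclude that $F_j\to\Phi$.

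*The magnetisation.* For $y>0$, convexity in $y$ gives $m_j\to\bar m$. By monotonicity, $\limsup m_j(\tau,0)\le\bar m(\tau,0)$.

For the lower bound at $y=0$, let $\tau>\varepsilon>0$. By (2.7) and monotonicity in $\tau$,
$$F_j(\tau,y)-F_j(\tau-\varepsilon,y)\le\tfrac12\varepsilon\,m_j(\tau,y)^2+o(1).$$
The error is uniform in $y$, so we may let $y\downarrow0$ before $j\to\infty$. Since $\Phi(\tau,0)=\frac32\tau^2$, the limit $\varepsilon\downarrow0$ gives
$$\liminf m_j(\tau,0)^2\ge6\tau=\bar m(\tau,0)^2.$$
The convergence is uniform because $m_j$ is monotone in each variable and $\bar m$ is continuous. ∎

*Proof of Theorem 1.1.* An increase of $j$ by one multiplies $\tau$ and $y$ by $e^2+o(1)$ and $e^3+o(1)$. We can therefore choose $j=j(\beta,h)$ so that $(\tau,y)$ stays in a compact set that omits the origin. Then $j\sim\Theta$, and in scaled variables (1.1) becomes
$$y=-\tau m(1+o(1))+\tfrac16m^3(1+o(1)).$$
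It suffices to consider sequences along which $(\tau,y)$ converges. If $\bar m>0$ at the limit, the result follows from Proposition 2.8.

Otherwise the limit has $y=0$ and $\tau<0$. When $h=0$, both $M$ and $\bar M$ vanish. When $0<y\le y_1$, GHS gives $m_j(\tau,y_1)/y_1\le m_j(\tau,y)/y\le\chi e^{-2j}$. Both bounds tend to $1/|\tau|$ as $j\to\infty$ and then $y_1\downarrow0$, in agreement with (1.1). ∎

*Proof of Corollary 1.2.* The first statement follows from (1.2), (2.4) and $B\zeta_\infty^2=8\pi^2/9$.

For the second, choose $j$ so that $\tau$ is of order one. By GHS and Proposition 2.8,
$$\sum_x\langle\sigma_0;\sigma_x\rangle_{\beta,0}\ge e^{2j}\big(m_j(\tau,1)-m_j(\tau,0)\big)\ge ce^{2j}.$$
By (R2), the summand is at most $C\omega(x)e^{-\mathfrak m|x|/2}$, so the sum is at most $C(1+\mathfrak m^{-2})$. Thus $\mathfrak m\le Ce^{-j}$, whereas $M^2\ge cje^{-2j}$. ∎

## 3 Preliminaries to proof of Theorem 2.2

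### 3.1 Currents and backbones

A current $\mathbf n$ assigns a non-negative integer to each bond, and is identified with a multigraph. Its sources $\partial\mathbf n$ are the vertices of odd degree. Let $\mathbf Z^S$ be the measure on currents with sources $S$ and weights $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$, scaled to have total mass $\langle\sigma_S\rangle$. We write $\mathbf Z^{S,S'}=\mathbf Z^S\otimes\mathbf Z^{S'}$, and $uX$ for $\{u\}\cup X$. Connections refer to $\mathbf n_1+\mathbf n_2$ unless we say otherwise.

We use the *switching principle* [Aiz, ADC] in the following form. Let $\mathbf k$ be a sub-multigraph of $\mathbf n_1+\mathbf n_2$ with given sources, chosen as a function of the sum. On the event that $\mathbf k$ exists, exchange of the two currents on $\mathbf k$ maps $\mathbf Z^{S,S'}$ to $\mathbf Z^{S\triangle\partial\mathbf k,\,S'\triangle\partial\mathbf k}$. The currents may belong to different models, provided the couplings agree on $\mathbf k$. Two standard consequences are
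$$V_4(u,v,x,y)=2\,\mathbf Z^{ux,vy}[u\leftrightarrow v],\qquad\langle\sigma_u\sigma_v;\sigma_X\rangle=\mathbf Z^{uvX,\varnothing}[u\not\leftrightarrow v].\tag{3.1}$$

Fix an order on the bonds. To explore the *backbone* from a source $x$, examine in order the unexamined bonds at the present vertex until one with odd current is found, cross it, and repeat. Let $\Pi$ be an initial part of this exploration which has examined the bonds $\bar\Pi$ and arrived at $y$. Summation over the current gives $\mathbf Z^S[\Pi]=\varrho(\Pi)\langle\sigma_S\sigma_x\sigma_y\rangle_{\setminus\bar\Pi}$, where
$$\varrho(\Pi)=\frac{\prod_{e\text{ crossed}}\tanh J_e}{\big\langle\prod_{e\in\bar\Pi}(1+\sigma_e\tanh J_e)\big\rangle_{\setminus\bar\Pi}}.\tag{3.2}$$
The subscript indicates deleted bonds. By Griffiths' inequality, the denominator is non-decreasing in every coupling. The sum of $\varrho(\Pi)$ over explorations that have just reached $y$ for the first time is $\langle\sigma_x\sigma_y\rangle$.

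*Proof of Lemma 2.4.* Let $h=0$. Split each bond into an old bond with coupling $J'$ and a new bond with coupling $J-J'$, and put the new bonds first in the order. By (3.2), the weight of an exploration that crosses only old bonds does not decrease when the new couplings are set to zero. Backbones of this kind contribute at most $\langle\sigma_x\sigma_y\rangle_{J'}$.

For the other backbones, let $(u,v)$ be the first new bond crossed. By our choice of order, it is crossed at the first visit to $u$. The exploration up to that visit contributes at most $\langle\sigma_x\sigma_u\rangle_{J'}$, and the remainder at most $(J-J')_{uv}\langle\sigma_v\sigma_y\rangle_J$.

For $h>0$, switching gives $\langle\sigma_x;\sigma_y\rangle=\mathbf Z^{xy,\varnothing}[x\not\leftrightarrow\mathfrak g]$. By conditioning on the cluster of $\mathfrak g$, this is the $\mathbf Z^{\varnothing,\varnothing}$-average of the zero-field two-point function on the complement of that cluster. We apply the case $h=0$ on the complement, enlarge the $J'$-correlations by Griffiths' inequality, and average. ∎

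### 3.2 Crossings of annuli

In the rest of Section 3 and in Section 4, all currents belong to local models at the same $\beta$. We first show that long connections have large volume.

**Lemma 3.1.** *Let $\rho\ge r/2$, and let $a+\Lambda_\rho\subset\Lambda_\ell$ contain no sources. The event that the cluster of $a$ within this box reaches the boundary, and has fewer than $\rho^2j^{-10}$ vertices, has $\mathbf Z^{S,S'}$-measure at most $e^{-j^3}$.*

*Proof.* Sum over a boundary point $b$ of the cluster, and switch along a path from $a$ to $b$. Now $a$ is a source of $\mathbf n_1$. Its backbone, stopped at the boundary of the box, lies in the cluster, and so crosses at most $4\rho^2j^{-10}$ bonds.

Let $\beta'=\beta_c-j^{10}\rho^{-2}$. By (3.2), the weight of this backbone is at most $C$ times its weight in the free box at $\beta'$. The total is thus at most $C\rho^6\max_{|y|=\rho}G_{\beta'}(y)$. Since $L(\beta')\le C\rho j^{-4}$ by (1.10), the claim follows. ∎

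Let $\mathcal A(\rho,R)=\{\rho\le|z|\le R\}$, and let $\mathcal A(R,\infty)$ be the complement of $\{|z|<R\}$. A *crossing cluster* of an annulus is a cluster, within the annulus, that joins its two boundaries. We always take $\rho\ge r$ and $10^4\rho\le R\le\ell/10$.

A source set $S$ is *spread* if it consists of the following:

- an odd subset of an admissible set, or the empty set, whose points are given radius $\ell$;
- boundedly many points $z\in\Lambda_{\ell/10}$, whose radii $\max(|z|,r)$ differ pairwise by factors of at least $2$.

The correlation of two such points is at most $C$ times the inverse square of the larger radius. If the radii are $\rho_1\le\rho_2\le\cdots$, the Wick bound gives
$$\langle\sigma_S\rangle\le CW(S),\qquad W(S)=(\rho_2\rho_4\rho_6\cdots)^{-2}.\tag{3.3}$$

**Lemma 3.2.** *Let $S$ be spread, with an even number of points in $\Lambda_\rho$ and the others in $\mathcal A(R,\infty)$. Let $\varepsilon=j^C(\rho/R)^2W(S)$.*

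*(i) The $\mathbf Z^{S,\varnothing}$-measure of the event that $\mathcal A(\rho,R)$ is crossed is at most $\varepsilon$.*

*(ii) If $S\cap\Lambda_\rho=\varnothing$, then the restrictions of a $\mathbf Z^S$-current to $\Lambda_\rho$ and $\mathcal A(R,\infty)$ are independent, and the first is distributed as under $\mathbf Z^\varnothing$, up to an error $\varepsilon$ in total variation.*

*(iii) If $S\subset\Lambda_\rho$, then the marginal of $\mathbf Z^S$ on $\Lambda_\rho$ is independent of the local model, up to an error $\varepsilon$.*

*Proof.* By Lemma 3.1, outside a set of measure $e^{-j^2}$, each crossing cluster contains at least $j^{-C}\rho^2R^2$ pairs
$$(a,b)\in\mathcal A(2\rho,4\rho)\times\mathcal A(R/4,R/2).\tag{3.4}$$
By switching and (3.3), the measure of the event that a given pair is connected in the annulus is at most $\langle\sigma_S\sigma_a\sigma_b\rangle\langle\sigma_a\sigma_b\rangle\le CR^{-4}W(S)$. There are $O(\rho^4R^4)$ pairs, so (i) follows from Markov's inequality.

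When there is no crossing, we can exchange the two currents on all clusters that meet $\Lambda_\rho$. This swaps their restrictions to $\Lambda_\rho$ and preserves their restrictions to $\mathcal A(R,\infty)$, which gives (ii) and (iii). ∎

**Lemma 3.3.** *Let $S=uX$ and $S'=vX'$, where $u,v\in\Lambda_r$ and $X,X'$ are odd subsets of an admissible set. The $\mathbf Z^{S,S'}$-measure of the event that $\mathcal A(\rho,R)$ has three or more crossing clusters is at most $j^C(\rho/R)^2W(S)W(S')$.*

*Proof.* Each current crosses the annulus by itself. On the event in question there is therefore a crossing cluster such that both currents cross outside it.

We count pairs (3.4) in this cluster, and switch along a path from $a$ to $b$ inside it. Afterwards each current still crosses $\mathcal A(4\rho,R/4)$, and now has two sources inside that annulus. Lemma 3.2(i) applies to each current separately, with $W(Sab)\le\rho^{-2}W(S)$. The measure is thus at most
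$$j^C(\rho R)^{-2}(\rho R)^4\big((\rho/R)^2\rho^{-2}\big)^2W(S)W(S'),$$
as required. ∎

## 4 Proof of Theorem 2.2

### 4.1 Mixing

For $X$ an odd subset of an admissible set, let $\bar{\mathbf Z}^{uX}=\ell^{|X|+1}\mathbf Z^{uX}$. This measure has bounded mass.

**Proposition 4.1.** *Let $\rho\ge r$, $R=\rho e^{s^6}\le\ell/10$ and $u\in\Lambda_\rho$. Under $\bar{\mathbf Z}^{uX}$, the joint distribution of the restrictions to $\Lambda_\rho$ and $\mathcal A(R,\infty)$ is within $e^{-s}$, in total variation, of a product. The inner factor is a probability measure $\alpha_u$ that depends neither on $X$ nor on the local model. The outer factor is the marginal of $\bar{\mathbf Z}^{0X}$.*

*Proof.* We add a sourceless current, and mark intermediate scales at a rate proportional to the volume of the cluster of $u$. We then cut the cluster at the first marked scale. In Steps 1–4 we assume only that $R\ge\rho e^{s^6/2}$.

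*Step 1: scales.* Let $\mu=s^{-3}$ and $m=\lceil2s/\mu\rceil$. Call an integer $n$ *regular* if $i^2G_c(ie_1)\le2n^2G_c(ne_1)$ for $n/j\le i\le n$. For $n\le\ell$, the quantity $n^2G_c(ne_1)$ lies between $c/j$ and $C$. If $n$ is not regular, a decrease of $n$ by a factor at most $j$ doubles this quantity. Hence there is a regular integer within a factor $e^{C\log^2j}$ of any $n$.

We can therefore choose $\rho=\rho_0<\rho_1<\dots<\rho_{m+2}=R$, with consecutive ratios at least $e^{20s}$ and with $\rho_1,\dots,\rho_m$ regular. Let $b_i=e^{10s}\rho_i$ and $\Delta_i=[\rho_i/10,\rho_i/5]^4\cap\mathbb Z^4$. For $1\le i\le m$, let
$$N_i=\frac1{|\Delta_i|}\sum_{v\in\Delta_i}\frac{\mathbb 1\{u\leftrightarrow v\text{ in }\Lambda_{b_i}\}}{G_c(v-u)},\qquad Y_i=\prod_{i'\le i}(1-\mu N_{i'})_+,\qquad Y_0=1.$$
In Steps 2–3 we also allow $X=\{x\}$ with $\rho_{i+1}/10\le|x|\le\rho_{m+1}$. We write $W=W(uX)$.

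*Step 2: the tail of $N_i$.* We claim that
$$\mathbf Z^{uX,\varnothing}[(\mu N_i-1)_+]\le e^{-20s}W.\tag{4.1}$$
Let $k=2\lceil s\rceil$ and $c_i=(|\Delta_i|G_c(\rho_ie_1))^{-1}\le Cj\rho_i^{-2}$. Let $n$ be the number of points of $\Delta_i$ connected to $u$. By MMS, $N_i\le c_in$.

Given a symmetric set $\mathcal S\subset\Delta_i^2$, let $n_{\mathcal S}$ count the $k$-tuples of these points whose pairs all lie in $\mathcal S$. Let $\vartheta$ be the larger of $1$ and the Hilbert–Schmidt norm of the matrix $c_i\langle\sigma_v\sigma_{v'}\rangle\mathbb 1_{\mathcal S}$.

By switching, the measure of the event that $v_1,\dots,v_k$ are connected to $u$ is at most $\langle\sigma_{uX}\sigma_{v_1}\cdots\sigma_{v_k}\rangle\langle\sigma_{v_1}\cdots\sigma_{v_k}\rangle$. The product of the two Wick sums has at most $(Ck)^k$ terms. Each is a union of cycles and of $(|X|+1)/2\le4$ paths with endpoints in $uX$. We sum over each $v$ with weight $c_i$. A cycle through $d$ points gives at most $\vartheta^d$. A path through $d$ points gives at most $Cj\vartheta^d$ times the inverse square radius of $X$. Thus
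$$c_i^k\,\mathbf Z^{uX,\varnothing}[n_{\mathcal S}]\le j^C(Ck\vartheta)^kW.\tag{4.2}$$

If $\mathcal S$ consists of the pairs at distance at least $\rho_i/j$, then regularity gives $\vartheta^2\le C\log j$. If $\mathcal S$ consists of all pairs in a box of side $4\rho_i/j$, then $\vartheta=1$.

Take $O(j^4)$ such boxes, so that every ball of radius $\rho_i/j$ centred in $\Delta_i$ lies in one of them. Let $n_*$ be the largest number of our $n$ points in a box. There are at least $(n-kn_*)_+^k$ tuples of the first kind. Hence (4.2) gives $\mathbf Z^{uX,\varnothing}[N_i^k]\le j^C(Ck^2)^kW$. Since $(\mu N_i-1)_+\le(\mu N_i)^k$, this proves (4.1).

*Step 3: cutting at a mark.* The superscripts "in" and "out" denote restriction to $\Lambda_\rho$ and $\mathcal A(R,\infty)$. We claim that, for $|F|\le1$,
$$\begin{aligned}&\mathbf Z^{uX,\varnothing}\big[F(\mathbf n_1^{\rm in},\mathbf n_1^{\rm out})(Y_{i-1}-Y_i)\big]\\&\qquad=\frac\mu{|\Delta_i|}\sum_{v\in\Delta_i}\frac{\mathbf Z^{uv,\varnothing,vX}\big[F(\mathbf n_1^{\rm in},\mathbf n_3^{\rm out})\,Y_{i-1}(\mathbf n_1+\mathbf n_2)\big]}{G_c(v-u)}+O(e^{-10s}W).\end{aligned}\tag{4.3}$$
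By (4.1), we may replace $Y_{i-1}-Y_i$ by $\mu N_iY_{i-1}$.

Fix $v\in\Delta_i$. Let $\mathcal G$ be the event that $u\leftrightarrow v$ in $\Lambda_{b_i}$, and that the sum contains a sub-multigraph $\mathbf k$ with sources $vX$ which has no bond in $\Lambda_\rho$ and includes every bond of the sum in $\mathcal A(R,\infty)$. Switching on $\mathbf k$ gives
$$\mathbf Z^{uX,\varnothing}[F(\mathbf n_1^{\rm in},\mathbf n_1^{\rm out})Y_{i-1};\mathcal G]=\mathbf Z^{uv,vX}[F(\mathbf n_1^{\rm in},\mathbf n_2^{\rm out})Y_{i-1};\mathcal G].$$
Also, $\mathbf Z^{uX,\varnothing}[u\leftrightarrow v,\mathcal G^c]=\mathbf Z^{uv,vX}[\mathcal G^c]$.

Under $\mathbf Z^{uv,vX}$, the event $\mathcal G$ occurs if $\mathbf n_1$ does not cross $\mathcal A(\rho_i,b_i)$ and $\mathbf n_2$ does not cross $\mathcal A(b_{i-1},\rho_i/10)$. Indeed, $\mathbf k$ can then be formed from the clusters of $\mathbf n_2$ that avoid $\Lambda_{b_{i-1}}$ and the clusters of $\mathbf n_1$ that meet $\mathcal A(b_i,\infty)$. By Lemma 3.2(i),
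$$\mathbf Z^{uv,vX}[\mathcal G^c]\le j^Ce^{-20s}\rho_i^{-2}W.$$
With the same error, Lemma 3.2(ii) replaces $\mathbf n_2$ in $\Lambda_{b_{i-1}}$ by an independent sourceless current. Since $G_c(v-u)\ge c\rho_i^{-2}/j$, this proves (4.3).

*Step 4: absence of marks.* For $\rho_{i+1}/10\le|x|\le\rho_{m+1}$, let $\phi_i(x)=\mathbf Z^{ux,\varnothing}[Y_i]/G_c(x-u)$. By (2.2) and the gradient bound in (R2), both $\phi_0(x)$ and the ratios $\langle\sigma_v\sigma_x\rangle/G_c(x-u)$ for $v\in\Delta_i$ equal $1+O(e^{-10s})$. With $F=1$, (4.3) becomes
$$\phi_i(x)=\phi_{i-1}(x)-\frac\mu{|\Delta_i|}\sum_{v\in\Delta_i}\phi_{i-1}(v)+O(e^{-9s}).$$
Since $(1+\mu)^m\le e^{2s+1}$, induction gives
$$\phi_i(x)=(1-\mu)^i+O(e^{-6s}).\tag{4.4}$$
In particular, $\phi_m\le2e^{-2s}$.

For the original set $X$, Lemma 3.1 shows that the cluster of $u$ contains at least $j^{-C}\rho_{m+1}^2$ points $x\in\mathcal A(\rho_{m+1}/4,\rho_{m+1}/2)$, outside a set of measure $e^{-j^2}$. By switching and Lemma 3.2(ii),
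$$\mathbf Z^{uX,\varnothing}[Y_m]\le j^C\rho_{m+1}^{-2}\sum_x\mathbf Z^{ux,xX}[Y_m]+e^{-j^2}\le j^Ce^{-2s}W.\tag{4.5}$$

*Step 5: conclusion.* We sum (4.3) over $i$ and use (4.5). Up to an error $j^Ce^{-2s}$, the joint distribution under $\bar{\mathbf Z}^{uX}$ is
$$\sum_{i=1}^m\frac1{|\Delta_i|}\sum_{v\in\Delta_i}\alpha_{u,v}\otimes(\bar{\mathbf Z}^{vX})^{\rm out}.\tag{4.6}$$
Here $\alpha_{u,v}$ is a positive measure. By (4.4), its mass is $\mu(1-\mu)^{i-1}+O(e^{-6s})$. By Lemma 3.2(iii), it is independent of the local model up to $O(e^{-10s})$.

It follows that the outer marginal is independent of $u$, up to $j^Ce^{-2s}$. We apply this fact with the radii $(\sqrt{\rho R},R)$, and then apply (4.6) with the radii $(\rho,\sqrt{\rho R})$. On $\mathcal A(R,\infty)$, every outer factor in (4.6) can now be replaced by that of $\bar{\mathbf Z}^{0X}$. The inner factors add up to a measure of mass $1+O(e^{-2s})$, which we normalise to obtain $\alpha_u$. ∎

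### 4.2 A reference model

Let $\langle\cdot\rangle^*_\beta$ be the model on a very large box, with coupling $\beta$ on the bonds that meet $\Lambda_\ell$ and coupling $\beta_c$ on the others. By Lemma 2.5 and Griffiths' inequality, its two-point function on $\Lambda_{\ell j^2}$ is within $j^Ce^{-2j}$ of $G_c$. In particular, it is a local model.

**Lemma 4.2.** *There is an admissible pair $X_0=\{x_0,y_0\}\subset\Lambda_{\ell j^2}$ such that, in the reference model and uniformly in $\beta$,*
$$\sum_aK(a)V_4(0,a,x_0,y_0)=o(1)\,G_c(x_0)G_c(y_0),\qquad\langle Q_0;\sigma_{X_0}\rangle^*_\beta\ge j^{-C}\ell^{-4}.\tag{4.7}$$
*For $a\in\Lambda_r$, the quantity $\langle\sigma_0\sigma_a;\sigma_{X_0}\rangle^*_\beta$ varies with $\beta$ by at most $j^Ce^{-s/25}\ell^{-4}$.*

*Proof.* First consider the critical model on $\mathbb Z^4$, and let $n=\ell j^2$. We sum over $x,y\in\Lambda_n$ with $|x|,|y|,|x-y|>2\ell$. Since $\chi_n\ge cn^2/j$, the sum of $G_c(x)G_c(y)$ is at least $\chi_n^2/2$.

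By MMS, $\sum_{x\in\Lambda_n}G_c(z-x)\le\chi_n$. For $|z|\ge2n$, this sum is also at most $Cj\chi_nn^2/|z|^2$. For $|a|>e^{j/2}$, Lemma 1.3 gives
$$\gamma G_c(z)G_c(z-a)\le Cj^{-c_0}\omega(z)\omega(z-a).\tag{4.8}$$
The remaining values of $a$ have total $K$-weight $O(e^{-j})$, and for them we use $V_4\le2G_c(x)G_c(y-a)$. By (1.11), the sum over $x,y$ of $\sum_aK(a)V_4(0,a,x,y)$ is therefore at most $Cj^{-c_0}s^7\chi_n^2$. Thus some pair obeys the first bound in (4.7) at $\beta_c$.

Next we vary $\beta$. By (1.5), the two-point functions have derivative $O(j)$. The derivative of $V_4(0,a,x_0,y_0)$ is non-negative, and is bounded above by the product terms of (1.6). In each such term, we bound $V_4(z',\cdot)$ by twice a pairing in which the pair not containing $z'$ is at distance at least $\ell$. The derivative is then $O(j\ell^{-2})$.

Since $|\beta-\beta_c|\le j^2e^{-s/25}\ell^{-2}$, this proves the last statement and extends the first bound to all $\beta$. Finally, by the definition of $V_4$,
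$$\langle Q_0;\sigma_{X_0}\rangle^*_\beta=(1+o(1))\,G_c(x_0)G_c(y_0),$$
and (1.9) gives the second bound. ∎

### 4.3 Completion of proof

Let $u,v\in\Lambda_r$, and let $X$ be admissible. If $u\not\leftrightarrow v$ in the second identity of (3.1), then $u$ is connected to some $x\in X$. Let $n_x$ be the number of points of $X$ connected to $x$. Switching gives
$$\langle\sigma_u\sigma_v;\sigma_X\rangle=\sum_{x\in X}\mathbf Z^{ux,\,v(X\setminus x)}\big[\mathbb 1\{u\not\leftrightarrow v\}/n_x\big].\tag{4.9}$$

*Decomposition into annuli.* Let $N=\lfloor s/4\rfloor$ and $r_i=re^{is^6}$. Let
$$D_0=\Lambda_{r_1},\qquad D_i=\mathcal A(r_{i-1},r_{i+1})\quad(1\le i\le2N),\qquad D_{2N+1}=\mathcal A(r_{2N},\infty).$$
Consecutive regions overlap in $O_i=\mathcal A(r_i,r_{i+1})$. We define the following functions.

- $I_0$ is the indicator that $u\not\leftrightarrow v$ in $D_0$.
- For $1\le i\le2N$, $I_i$ is the indicator that $D_i$ has at least two crossing clusters.
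- $I_{2N+1}$ is the indicator that at least two clusters of $D_{2N+1}$ cross $O_{2N}$, divided by the number of points of $X$ connected to $x$ in $D_{2N+1}$.

We claim that if no $O_i$ has three crossing clusters, then the integrand in (4.9) equals $\prod_iI_i$.

If $u\not\leftrightarrow v$, then all the indicators equal $1$. Moreover, the cluster of $x$ contains only one crossing cluster of $O_{2N}$, so $n_x$ can be computed in $D_{2N+1}$.

Conversely, suppose that all the indicators equal $1$, and that $u\not\leftrightarrow v$ in $\Lambda_{r_{i+1}}$. The two crossing clusters of $O_i$ are joined to $u$ and $v$ respectively. A shortest path between them in $\Lambda_{r_{i+1}}\cup D_{i+1}$ cannot cross $O_i$. It therefore lies in $\Lambda_{r_{i+1}}$ or in $D_{i+1}$, and both are excluded. The claim follows by induction on $i$.

Let $F_n=I_{2n}I_{2n+1}$. Write $\mathsf i$ for the inner data $(u,v)$, and $\mathsf o$ for the outer data, namely the local model, $X$ and $x$. Let
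$$H(\mathsf i,\mathsf o)=\bar{\mathbf Z}^{ux}\otimes\bar{\mathbf Z}^{v(X\setminus x)}[F_0F_1\cdots F_N].$$
By Lemma 3.3,
$$\ell^{|X|+2}\langle\sigma_u\sigma_v;\sigma_X\rangle=\sum_{x\in X}H(\mathsf i,\mathsf o)+O(e^{-s}).\tag{4.10}$$

*Factorisation at a gap.* The annulus $O_{2n}$ separates $F_0,\dots,F_{n-1}$ from $F_{n+1},\dots,F_N$. By Proposition 4.1, the integral of a product that does not involve the index $n$ factorises, with error $O(e^{-s})$. The first factor depends only on $\mathsf i$, and the second only on $\mathsf o$.

For $0<n<N$, the $\alpha_u\otimes\alpha_v$-probability that $F_n=0$ is at most some $\varepsilon_j=o(1)$. Indeed, up to an error $j^Ce^{-s}$, Proposition 4.1 allows us to compute it in the reference model, with outer sources $x_0,y_0$ and with any inner sources in $\Lambda_r$. If $F_n=0$, then the inner sources are connected. By (3.1) and (4.7), this has probability $o(1)$ for the inner sources $0,a$ with a suitable $a$.

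A set $P\subset\{1,\dots,N-1\}$ contains at least $|P|/2$ pairwise non-adjacent indices. Repeated factorisation therefore bounds the integral of $\prod_{n\in P}(1-F_n)$ by
$$C\varepsilon_j^{|P|/2}+CNe^{-s}.\tag{4.11}$$

*Rank one.* Consider
$$H(\mathsf i,\mathsf o)H(\mathsf i',\mathsf o')-H(\mathsf i,\mathsf o')H(\mathsf i',\mathsf o).\tag{4.12}$$
We write $F_n=1-(1-F_n)$ for $0<n<N$ and expand. Each of the two products becomes a sum over pairs $(P,P')$ of subsets of $\{1,\dots,N-1\}$.

Suppose that some index lies in neither $P$ nor $P'$, and exchange the parts of $P$ and $P'$ above the first such index. This is an involution which preserves signs. By factorisation, it matches a term of the first product with a term of the second, up to $O(e^{-s})$.

If there is no such index, then $P$ or $P'$ has at least $(N-1)/2$ elements, and we use (4.11). Thus the modulus of (4.12) is at most
$$C4^N\big(\varepsilon_j^{(N-1)/4}+Ne^{-s}\big)\le e^{-s/2}.$$

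Now take $\mathsf o'$ from the reference model with the set $X_0$. We sum over $\mathsf i$ and $\mathsf i'$ with the weights that define $\mathcal E_0$ and $Q_0$, and use (4.10). The result is
$$\big|\langle\mathcal E_0;\sigma_X\rangle\langle Q_0;\sigma_{X_0}\rangle^*_\beta-\langle\mathcal E_0;\sigma_{X_0}\rangle^*_\beta\langle Q_0;\sigma_X\rangle\big|\le Ce^{-s/2}\ell^{-|X|-6}.$$
We set $p_j(\beta)=\langle\mathcal E_0;\sigma_{X_0}\rangle^*_\beta/\langle Q_0;\sigma_{X_0}\rangle^*_\beta$. All statements of Theorem 2.2 now follow from Lemma 4.2 and (1.5). ∎

## 5 Flow of coupling constants: proof of Theorem 2.3

In this section $h=0$ and $\beta<\beta_c$. We use $t=\frac12\log\chi$ as the parameter, and a dot denotes $d/dt$. The renormalised coupling constant is $g=w\zeta^2$.

### 5.1 The flow equation

Let $\nu_n=\chi^{2-3n}V_{2n}\ge0$. Then $\nu_1=G_\beta/\chi$ is a probability distribution on $\mathbb Z^4$, and $\|\nu_2\|=w$.

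For $t\in[j,j+1]$ we use the kernel $K$ of scale $j$, and define $\kappa=p_j/q$ and
$$(\mathcal LF)(X)=\tfrac12\chi^2\sum_{z,z'}K(z-z')F(z,z',X),$$
$$\mathcal B_n(X)=\tfrac12\sum_Y\sum_{z,z'}K(z-z')\,\nu(z,Y)\,\nu(z',X\setminus Y).$$
Here $Y$ runs over the odd subsets of $X=(x_1,\dots,x_{2n})$ with $3\le|Y|\le2n-3$. In particular, $\mathcal B_2=0$.

These definitions depend on $\theta$, which we call the *level*, whereas $\nu_n$ does not. We will use three levels. A number or function is *negligible at level $\theta$* if its modulus or norm is $O(e^{-ct^\theta})$. We write $\approx$ and $\lessapprox$ for equality and inequality up to a negligible term. Since $K\le Cr^{-4}$,
$$\|\mathcal LF\|\le e^{Ct^{7\theta}}\|F\|.\tag{5.1}$$
Thus the operator $\mathcal L$ of level $\theta/8$ preserves negligibility at level $\theta$.

**Proposition 5.1.** *For $n\le4$ we have $\|\nu_n\|\le t^C$, and configurations of diameter exceeding $t^5e^t$ contribute $O(e^{-t^2})$ to each moment of $\nu_n$. With $*_i$ denoting convolution in the $i$-th variable,*
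$$\dot\nu_1\approx-2\nu_1+2\kappa\,(\nu_1*K*\nu_1-\mathcal L\nu_2),\tag{5.2}$$
$$\dot\nu_n\approx-(6n-4)\nu_n+2\kappa\Big(\sum_{i=1}^{2n}(\nu_1*K)*_i\nu_n+\mathcal B_n-\mathcal L\nu_{n+1}\Big)\qquad(n=2,3,4).\tag{5.3}$$
*The error in (5.2) remains negligible after multiplication by $(1+|x|e^{-t})^4$.*

*Proof.* By (R4), $L\le C\sqrt t\,e^t$, and our model is a limit of local models.

By FKG, $|\langle\sigma_S;\sigma_{S'}\rangle|\le\sum_{x\in S,\,y\in S'}G_\beta(x-y)$. A cumulant vanishes when its arguments split into two independent groups. Hence each cumulant below is $O(e^{-cd/L})$, where $d$ is the diameter of its arguments. This gives the tail bound and allows us to restrict to $d\le t^5e^t$. The Wick bound then gives $\|\nu_n\|\le t^C$.

Let $\mathcal O=\mathcal E_0-p_jQ_0$. By (1.6), and since $\dot\beta\le Ct/\chi$, it suffices to show that
$$\chi^{1-3n}\sum_{x_1,\dots,x_{2n}}|\langle\mathcal O;\sigma_{x_1};\dots;\sigma_{x_{2n}}\rangle|\le t^Ce^{-s/50}.\tag{5.4}$$
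The summand is a linear combination of terms $\langle\mathcal O;\sigma_Y\rangle$, each multiplied by correlations of the remaining spins. By (1.5), with $\sigma_0\sigma_a$ in place of $\mathcal O$, it is bounded by a multiple of the Wick sum for $\omega$ in which $0$ is not paired with $a$.

This bound has two consequences. First, replacement of $p_j$ by $p_j(\beta)$ changes the left-hand side of (5.4) by at most $t^Ce^{-s/50}$. Second, configurations in which some $x_i$ is within distance $\ell$ of the origin or of another point contribute at most $t^C\ell^2e^{-2t}\le t^Ce^{-s/25}$.

The remaining configurations are admissible. By Theorem 2.2 they contribute at most $t^Ce^{-s/3}(e^t/\ell)^{2n+2}\le e^{-s/10}$. ∎

### 5.2 Initial bounds and the two-point function

Let $\eta_0=t^{7\theta_0-c_0}$ and $\eta=t^{-c_0/2}$, so that $t^{40\theta_0}\eta_0\le\eta$. Let
$$\epsilon=\|\mathcal L\nu_2\|,\qquad D_t(k)=\frac1{1+\xi^2|k|_2^2}\quad(k\in[-\pi,\pi]^4).$$
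Summation of (5.2) gives
$$\kappa(1-\epsilon)\approx1.\tag{5.5}$$

**Lemma 5.2.** *We have $t^{-C}\le w\le C$, $t^{-C}\le\zeta\le C$, $g\le Ct^{-c_0}$ and $\epsilon=O(\eta_0)$. Also, $\dot\zeta/\zeta=O(\eta_0)$, the fourth moment of $\nu_1$ is $O(\xi^4)$, and*
$$\sup_k|\hat\nu_1(k)\hat K(k)-D_t(k)|\le C\eta_0\log^2t.\tag{5.6}$$

*Proof.* Take $h=\chi^{-3/2}t^{C_1}$ with $C_1$ large. By (R4), $M(\beta,h)\le M(\beta_c,h)\le\chi h/2$. Then (1.7) gives $w\ge3t^{-2C_1}$. The tail bound of Proposition 5.1 gives $\zeta\ge t^{-C}$.

By the bound $V_4\le2GG$, configurations with two points within distance $e^{j/2}$ contribute negligibly to $\nu_2$ and to $\mathcal L\nu_2$. For the others we use (1.11), together with (4.8) for $G_\beta$. This gives $w\lessapprox\gamma$ and
$$\mathcal L\nu_2\lessapprox C\eta_0\,\nu_1*\nu_1.\tag{5.7}$$
In particular, $\epsilon$ and $\kappa-1$ are $O(\eta_0)$. By Chebyshev's inequality, $\chi\le2\sum_{|x|\le4\xi}G_\beta(x)$. Hence $\zeta\le C$, and $\gamma\zeta\le Ct^{-c_0}$ by Lemma 1.3. The bound on $g$ follows.

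Let $m_i(F)=\sum_x|x|_2^iF(x)$. The second moment of (5.2), together with (5.5), gives
$$\dot\zeta/\zeta\approx2\kappa\Big(\frac{m_2(\mathcal L\nu_2)}{m_2(\nu_1)}-2\epsilon\Big).\tag{5.8}$$
By (5.7) this is $O(\eta_0)$, so $\dot\xi/\xi=1+O(\eta_0)$. The fourth moment of (5.2) gives $\dot m_4\le3m_4+C\xi^4$, and therefore $m_4(\nu_1)=O(\xi^4)$.

It remains to prove (5.6). If $|k|\ge te^{-t}$, both terms are $O(t^{-2})$ by (R2). Otherwise $\hat K(k)\approx1$, and if $\xi|k|\le1/t$ both terms are $1+O(t^{-2})$.

In the remaining case we follow $\psi=1/(1-\hat\nu_1(k))$ from the time $t'=t-\log^2t$. By the fourth moment bound,
$$\psi(t')=(1+O(\eta_0))\,\xi(t')^{-2}|k|_2^{-2}\le e^{3\log^2t}.$$
We subtract the Fourier transform of (5.2) from its value at $k=0$ and use (5.7). As long as $\psi\le e^{4\log^2t}$, negligible terms can be absorbed, and we obtain
$$\dot\psi=-2(\psi-1)+O(\eta_0)\psi.$$
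This equation preserves the bound on $\psi$. Its solution is $\psi(t)=(1+O(\eta_0\log^2t))(1+\xi^{-2}|k|_2^{-2})$, which gives (5.6). ∎

Let $P_{\tau,t}$ be the compound Poisson distribution with
$$\hat P_{\tau,t}=\exp\Big(-2\int_\tau^t\kappa\,(1-\hat\nu_1\hat K)\Big).$$
Suppose that $0\le t-\tau\le t^{\theta_0}$. The part of (5.3) that is linear in $\nu_n$ evolves a function from time $\tau$ to time $t$ by convolving each variable with $P_{\tau,t}$, and multiplying by a constant $(1+O(\eta))e^{-(2n-4)(t-\tau)}$. This evolution preserves positivity. Since $\frac d{dt}\log D_t=-2(1-D_t)+O(\eta_0)$, (5.6) gives, uniformly in $k$,
$$\hat P_{\tau,t}=(1+O(\eta))\,D_t/D_\tau.\tag{5.9}$$

### 5.3 Comparison with trees

Given $t$ and a level $\theta$, let $t_0=t-t^\theta$, and let $E_\tau=D_\tau/D_{t_0}\le1$ for $\tau\in[t_0,t]$. Let $\mathcal T_n\ge0$ solve (5.3) on $[t_0,t]$ without the term $\mathcal L\nu_{n+1}$ and without the error, with initial values $(\mathcal T_2,\mathcal T_3,\mathcal T_4)=(\nu_2(t_0),0,0)$.

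The omitted term in (5.3) is non-positive. The omitted initial values have norm at most $t^C$, and their effect at time $t$ is reduced by a factor $t^Ce^{-2t^\theta}$. Therefore
$$\nu_n(t)\lessapprox\mathcal T_n(t)\qquad(n=2,3,4).\tag{5.10}$$
For $n=2$ this holds throughout $[t_0,t]$. By (5.9), Duhamel's formula and induction on $n$, for $\sum_ik_i=0$,
$$|\hat{\mathcal T}_n(\tau;k_1,\dots,k_{2n})|\le Cw(t_0)^{n-1}\prod_iE_\tau(k_i).\tag{5.11}$$

Let $K'$ and $\mathcal L'$ belong to level $\theta/8$. Integrals over $k$ are taken with respect to $d^4k/(2\pi)^4$. Since $E_t\le D_t+\xi(t_0)^2/\xi(t)^2$,
$$\chi^2\int\hat K'E_t^2\le C\zeta^2t^\theta.\tag{5.12}$$
By (5.1) and (5.10)–(5.12), for $n\le3$,
$$\mathcal L'\nu_{n+1}\lessapprox\mathcal L'\mathcal T_{n+1},\qquad\big|\widehat{\mathcal L'\mathcal T_{n+1}}\big|\le Ct^\theta\zeta^2w(t_0)^n\prod_{i=1}^{2n}E_t(k_i).\tag{5.13}$$

We next show that $w$ varies slowly. At any level, summation of (5.3) with $n=2$, together with (5.5), gives
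$$\dot w\approx2\kappa\big(4\epsilon w-\|\mathcal L\nu_3\|\big).\tag{5.14}$$
We use this at level $\theta_0/8$. By (5.13) and Lemma 5.2, $|\dot w|\le C\eta_0\big(w(t)+w(t-t^{\theta_0})\big)$.

Let $d_i$ be the supremum of $|w(\tau)-w(t)|$ over $\tau\in[t-it^{\theta_0},t]$. Then $d_i\le C_i\eta\,(w(t)+d_{i+1})$. Since $t^{-C}\le w\le C$, a bounded number of iterations gives
$$w(\tau)=w(t)(1+O(\eta))\qquad(0\le t-\tau\le2t^{\theta_0}).\tag{5.15}$$
The same estimate holds for $\zeta$, and hence for $g$. In particular, (5.10)–(5.11) give $\|\nu_3\|\le Cw^2$, which is the bound on $V_6$ in Theorem 2.3.

**Lemma 5.3.** *At level $\theta_0/64$, with $I_m=\xi^4\int\hat KD_t^m$ and $\eta_1=t^{\theta_0}\eta$,*
$$\epsilon=\tfrac12g\,(I_2+O(\eta_1)),\qquad\|\mathcal L\nu_3\|=gw\,(2I_2+3I_3+O(\eta_1)),\tag{5.16}$$
$$m_2(\mathcal L\nu_2)=\big(2\epsilon+O(gt^{-c})\big)\,m_2(\nu_1).\tag{5.17}$$

*Proof.* We use the trees of level $\theta_0/8$, and the symbols $t_0$, $E$ and $\approx$ refer to that level.

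*Replacement by trees.* At each time $\tau\in[t_0,t]$, the term omitted from (5.3) is bounded by (5.13) with $\theta=\theta_0$. The factors $D_\tau/D_{\tau-\tau^{\theta_0}}$ in that bound are at most $E_\tau$. We insert this bound in Duhamel's formula for $\mathcal T_2-\nu_2$, and then in that for $\mathcal T_3-\nu_3$. In the latter, the difference of the terms $\mathcal B_3$ is controlled by the result for $n=2$ and by (5.10)–(5.11). At time $t$, for $n=2,3$, we obtain functions $f_n\ge0$ with
$$|\mathcal T_n-\nu_n|\lessapprox f_n,\qquad|\hat f_n|\le Ct^{2\theta_0}g\,w^{n-1}\prod_iE_t(k_i).$$
For $\mathcal L$ of level $\theta_0/64$, (5.1) and (5.12) now give
$$\|\mathcal L\mathcal T_n-\mathcal L\nu_n\|\le C\eta_1\,g\,w^{n-2}.\tag{5.18}$$

*Evaluation of the trees.* We have
$$\|\mathcal L\mathcal T_n\|=\tfrac12\chi^2\int\hat K(k)\,\hat{\mathcal T}_n(k,-k,0,\dots,0).$$
For $|k|>e^{-(t+t_0)/2}$, $E_t(k)$ is negligible, and so is this part of the integral.

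For smaller $k$, the tail bound of Proposition 5.1 gives $\hat\nu_2(t_0;k,-k,0,0)\approx w(t_0)$. Also $D_{t_0}(k)\approx1$, and the kernels of level $\theta_0/8$ have Fourier transform $\approx1$ at $k$. By (5.9) and (5.15),
$$\hat{\mathcal T}_2(\tau;k,-k,0,0)=(1+O(\eta))\,wD_\tau(k)^2.$$
The ten terms of $\mathcal B_3$ correspond to the partitions of six points into two triples. The momentum $k'$ on the internal line is $0$ in four of them and $\pm k$ in six. In Duhamel's formula, this line contributes
$$\int_{t_0}^t2e^{-2(t-\tau)}D_\tau(k')^2\,d\tau\approx(1+O(\eta))\int_0^1\frac{du}{(1+u\xi^2|k'|_2^2)^2}=(1+O(\eta))\,D_t(k').$$
Thus $\hat{\mathcal T}_3(t;k,-k,0,0,0,0)=(1+O(\eta))\,w^2D_t^2\,(4+6D_t)$. Since $I_2\le Ct^{\theta_0}$, this and (5.18) prove (5.16).

*The second moment.* With $P=P_{t_0,t}$, we can write $\mathcal L\mathcal T_2=P*P*b$. Here $b\ge0$ is a weighted sum of $\nu_2(t_0)$ over two of its arguments. By the tail bound, $b$ is concentrated on $|x|\le t^5e^{t_0}$, which is negligible relative to $\xi$.

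By Lemma 5.2 and the definition of $P$, we have $m_2(P)=(1+O(\eta))m_2(\nu_1)$ and $m_4(P)=O(\xi^4)$. Hence (5.17) holds with $\mathcal T_2$ in place of $\nu_2$ on the left-hand side, and $m_4(\mathcal L\mathcal T_2)\le Cgt^{\theta_0}\xi^4$.

By (5.18) and the Cauchy–Schwarz inequality, the positive part of $\mathcal L\mathcal T_2-\mathcal L\nu_2$ has second moment at most $Cg(\eta_1t^{\theta_0})^{1/2}\xi^2$. By (5.13) and the tail bound, the second moment of the negative part is negligible relative to $\xi^2$. This proves (5.17). ∎

### 5.4 Completion of proof of Theorem 2.3

We work at level $\theta_0/64$. Since $r/\xi$ is negligible,
$$I_3\approx\int_{\mathbb R^4}\frac{d^4k}{(2\pi)^4}\frac1{(1+|k|_2^2)^3}=\frac1{32\pi^2}.$$
When (5.16) is inserted in (5.14), the terms containing $I_2$ cancel. Together with (5.8) and (5.17), this gives
$$\frac{\dot w}w=-\frac3{16\pi^2}\,g\,(1+O(t^{-c})),\qquad\frac{\dot\zeta}\zeta=O(gt^{-c}).\tag{5.19}$$
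Therefore $\frac d{dt}(1/g)=\frac3{16\pi^2}+O(t^{-c})$, and
$$g=\frac{16\pi^2}{3t}\,(1+O(t^{-c})).\tag{5.20}$$
By (5.19), $\dot\zeta/\zeta$ is integrable. Thus $\zeta$ has a limit $\zeta_\infty\in(0,\infty)$, and $w=g/\zeta^2\sim6B/t$.

At every level, (5.5) gives $q/p_j\approx1-\epsilon$ on $[j,j+1]$. In particular, $q\sim p_j$ on this interval.

At level $\theta_0/64$, we compare the two ends of the interval, using the same kernel $K$ at both. Since $\partial I_2/\partial\log\xi=4I_3$, the increment of $I_2$ is $1/(8\pi^2)+O(\eta)$. By (5.15), (5.16) and (5.20),
$$\log\frac{q(j+1)}{q(j)}=-\frac{g(j)}{16\pi^2}\,(1+O(j^{-c}))=-\frac1{3j}+O(j^{-1-c}).$$
The error is summable, so $q(j)\sim Aj^{-1/3}$ for some $A\in(0,\infty)$. This completes the proof of Theorem 2.3, and hence of Theorem 1.1. ∎
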